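\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\kk}{\Bbbk}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\Sym}[1]{{\mathfrak S}_{#1}}
\newcommand{\Schur}{{\mathcal S}}
\newcommand{\Cat}{{\mathcal C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\YN}{Y(\gl_n)}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\numberwithin{equation}{subsection}

\title[Drinfeld functor in positive characteristic]
{Drinfeld Functor and Simple Modules of $\gl_N$ and Yangian
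in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Drinfeld functor from degenerate cyclotomic Schur algebras
to the reduced enveloping algebras of $\gl_N$, for every prime $p$.
It yields the dimensions of all simple modules of $\gl_N$, and of all
finite-dimensional simple modules of the Yangian $\YN$, in characteristic $p$.
The coefficients in the formula come from decomposition numbers which Elias
and Losev have expressed by $p$-Kazhdan-Lusztig polynomials.
\end{abstract}

\maketitle

\section*{Introduction}
This article is concerned with the simple modules of the Yangian $\YN$ and of
the Lie algebra $\gl_N$ over an algebraically closed field $\kk$ of
characteristic $p>0$.
Over $\mathbb C$, Drinfeld \cite{D} defined a functor from modules of the
degenerate affine Hecke algebra to modules of the Yangian.
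Arakawa \cite{A} proved that it takes a simple module to a simple module or
to zero, and deduced a Kazhdan-Lusztig formula for the irreducible characters.
Brundan and Kleshchev extended the character formula and the duality to
shifted Yangians and finite $W$-algebras (\cite{BK1,BK2}).

In characteristic $p$, the question for the Yangian contains a much older
one. By \cite{P2,GT1,GT2}, finding the dimensions of the simple modules of
truncated shifted Yangians is the same as finding the dimensions of the simple
$\gl_N$-modules. Such a module has a $p$-character $\chi$, which one may
assume nilpotent (\cite{WK,FP1}). The simple modules were classified in
\cite{FP2}, and their dimensions are divisible by $p^{\delta}$, where
$2\delta$ is the dimension of the orbit of $\chi$ (\cite{FP2,P1}).
For $p$ sufficiently large compared with $N$, Bezrukavnikov and Mirkovi\'c
proved Lusztig's conjectures on these modules (\cite{BM}), and Bezrukavnikov
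and Losev gave a dimension formula by Kazhdan-Lusztig polynomials (\cite{BL}).
Both works treat all semisimple Lie algebras.

The condition on $p$ is a serious one: already for $\chi=0$, the required
bound grows at least exponentially in $N$ (\cite{Wi}). For $\chi=0$ there is
now an answer for all $p$ in terms of $p$-Kazhdan-Lusztig polynomials
(\cite{RW,So}). For $\chi\ne0$ and small $p$, as far as we know, the dimensions
have been found only in special cases. These include subregular $\chi$
(\cite{J2}), $\chi$ with two Jordan blocks (\cite{CHT}), and the modules of
minimal dimension (\cite{GT2}). See also \cite{We} for a description of related
module categories by diagram algebras, and \cite{CHH} for Drinfeld polynomials
in characteristic $p$.

Our purpose is to treat all $p$ and all $\chi$. Let $\chi$ correspond to a
nilpotent matrix $e$ whose largest Jordan block has size $\ell$, and put
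$q_j=\dim(\ker e^j/\ker e^{j-1})$. We define an exact functor from modules of the
degenerate cyclotomic Schur algebra of level $\ell$ to $\gl_N$-modules with
$p$-character $\chi$, and prove the following.
\begin{enumerate}
\item The functor takes standard modules to parabolically induced Weyl modules
(Theorem \ref{Th:standard}).
\item It takes the simple module labelled by a $p$-restricted multipartition
$\mu$ to a $\gl_N$-module $L_\chi(\mu)$ which is simple or zero. Each simple
module with $p$-character $\chi$ is obtained exactly once
(Theorem \ref{Th:simple}).
\end{enumerate}
Let $(c_{\mu\lambda})$ be the inverse of the decomposition matrix of the
Schur algebra, and let $s_\lambda$ denote a Schur function. From (1) and (2)
we obtain:
\begin{enumerate}
\addtocounter{enumi}{2}
\item A multiplicity formula and a character formula (Theorem \ref{Th:main}).
In particular,
$$\dim L_\chi(\mu)=p^{\delta}\sum_{\lambda}c_{\mu\lambda}
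\prod_{j=1}^{\ell}s_{\lambda^{(j)}}(1^{q_j}).$$
\item The dimensions of all simple $\gl_N$-modules and of all
finite-dimensional simple $\YN$-modules (Theorem \ref{Th:all}).
\end{enumerate}
The numbers $c_{\mu\lambda}$ depend on $e$ only through $\ell$.
Elias and Losev \cite{EL} have expressed the decomposition matrix in question
by affine $p$-Kazhdan-Lusztig polynomials, so (3) is a modular counterpart of
the formulas of \cite{A} and \cite{BL}. We use their preprint only for this
interpretation; none of our proofs depends on it.

The Hecke algebra action we use is that of \cite{AS}. Our model is the
duality of \cite{BK2} over $\mathbb C$, from which we borrow the decomposition of
tensor space into permutation modules and the comparison with the centralizer
of $e$. In characteristic $p$ the enveloping algebra does not map onto the
commutant of the Hecke algebra, even for $e=0$. The main point is that
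surjectivity is restored by adding the centralizer \emph{group} of $e$
(Proposition \ref{pro:crucial}). We prove this by moving $\chi$ to infinity
along a line, in the spirit of the deformation arguments of \cite{PS}.
The group is then removed by a tensor product theorem of Steinberg type.

\section{Preliminaries}
All modules below are finite-dimensional over $\kk$, and all modules of
algebraic groups are rational.

\subsection{Reduced enveloping algebras}
\label{ss:reduced}
Let $V=\kk^N$ and $\g=\gl(V)$. For $x\in\g$, let $U_x$ be the quotient of $U(\g)$
by the central elements $y^p-y^{[p]}-\tr(xy)^p$ ($y\in\g$). Let $2\delta(x)$ be
the dimension of the conjugacy class of $x$. Each simple $\g$-module is a
$U_x$-module for exactly one $x$.

For an eigenvalue $c$ of $x$, let $e_c$ be the restriction of $x-c$ to the
generalized eigenspace. By the theorem of Weisfeiler-Kac and
Friedlander-Parshall (\cite{WK,FP1}, see also \cite{J1}), the simple
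$U_x$-modules $L$ correspond bijectively to the families $(L_c)_c$ of simple
$U_{e_c}$-modules, and
\begin{equation}
\label{eq:KW}
p^{-\delta(x)}\dim L=\prod_c p^{-\delta(e_c)}\dim L_c .
\end{equation}

Now fix a nilpotent $e\in\g$ with Jordan blocks of sizes
$\pi_1\le\dots\le\pi_n=\ell$. Put $\chi(y)=\tr(ey)$ and $\delta=\delta(e)$.
Choose a basis $v_{i,j}$ ($1\le i\le n$, $1\le j\le\pi_i$) with
$ev_{i,j}=v_{i,j-1}$, where $v_{i,0}=0$. Grade $V=\bigoplus_jV_j$ by
$\deg v_{i,j}=j$, and put
$$F_j=\ker e^j=V_1\oplus\dots\oplus V_j,\qquad q_j=\dim V_j,\qquad
m_j=q_j-q_{j+1}.$$
Thus $m_j$ is the number of blocks of size $j$. Let $P\subset GL(V)$ be the
stabilizer of the flag $(F_j)$, let $\p$ be its Lie algebra, and let
$\m=\bigoplus_{j<j'}\Hom(V_j,V_{j'})$. Then $\g=\m\oplus\p$.

The centralizer $\cc$ of $e$ in $\End(V)$ has dimension $\sum_jq_j^2$, so
$\dim\m=\delta$. Its unit group $C$ is a connected subgroup of $P$. It is the
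semidirect product of its unipotent radical and the group $R=\prod_jGL_{m_j}$,
which mixes the blocks of equal size and preserves each $V_j$.
Let $T\subset R$ be the torus whose element $(t_1,\dots,t_n)$ multiplies the
$i$-th block by $t_i$.

The form $\chi$ vanishes on $\p$, on $[\m,\m]$ and on $\m^{[p]}$. Hence $\p$
generates its restricted enveloping algebra $u(\p)$ in $U_e$. The subalgebra
$U_e(\m)$ generated by $\m$ is local of dimension $p^\delta$, and its radical is
generated by $\m_\chi=\{y-\chi(y)\mid y\in\m\}$.

\subsection{Standard modules}
Let $\Cat$ be the category of $U_e$-modules $Y$ with an action of $C$ such that
$g(yv)=(\Ad_gy)(gv)$ for $g\in C$, $y\in\g$, $v\in Y$, and such that the
differential of the $C$-action is the action of $\cc\subset\g$.
Define a character of $P$ by
$$\xi=\prod_{j}\det(F_j/F_{j-1})^{\dim F_{j-1}}.$$
For $Y\in\Cat$, let $\ch Y$ be the character of the $T$-module
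$\xi^{-1}\otimes Y/\m_\chi Y$.

For a $P$-module $E$, put
$$Z(E)=U_e\otimes_{u(\p)}(\xi\otimes E)\cong U_e(\m)\otimes\xi\otimes E .$$
This is an object of $\Cat$ by $g(u\otimes v)=\Ad_gu\otimes gv$. The functor $Z$ is
exact, and $\ch Z(E)$ is the $T$-character of $E$. Let $z$ be the generator
$1\otimes1$ of $Z(\kk)$. The usual tensor identity gives
$Z(V^{\otimes d})\cong Z(\kk)\otimes V^{\otimes d}$, with
$u\otimes v\mapsto u(z\otimes v)$.

A \emph{multipartition} is a sequence
$\lambda=(\lambda^{(1)},\dots,\lambda^{(\ell)})$ of partitions. It is
\emph{restricted} if $\lambda^{(j)}_i-\lambda^{(j)}_{i+1}<p$ for all $j$ and all
$i\ge1$. Each multipartition is uniquely of the form $\mu+p\kappa$ with $\mu$
restricted. Let $\lambda$ have size $d$. Let $\Sym{\lambda}\subset\Sym{d}$ be the Young
subgroup given by the parts of $\lambda^{(1)},\dots,\lambda^{(\ell)}$, read in this
order. Define $P$-modules
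$$\Gamma(\lambda)=\Bigl(\bigotimes_jF_j^{\otimes|\lambda^{(j)}|}\Bigr)^{\Sym{\lambda}}
\subset V^{\otimes d},\qquad
W(\lambda)=\bigotimes_jW_{\lambda^{(j)}}(F_j/F_{j-1}).$$
Here $W_{\lambda^{(j)}}$ is the Weyl module, which is zero if $\lambda^{(j)}$ has more
than $q_j$ parts. A Weyl module is a quotient of the corresponding product of
divided powers, so $W(\lambda)$ is a quotient of $\Gamma(\lambda)$. We call
$Z_\chi(\lambda)=Z(W(\lambda))$ a \emph{standard module}. One has
\begin{equation}
\label{eq:chZ}
\ch Z_\chi(\lambda)=\prod_js_{\lambda^{(j)}}(t_i\mid\pi_i\ge j).
\end{equation}

Let $K(\kappa)$ be the simple $R$-module of highest weight $\kappa$, regarded as a
$C$-module. We put $K(\kappa)=0$ if some $\kappa^{(j)}$ has more than $m_j$ parts.
On its Frobenius twist $K(\kappa)^{[1]}$ we let $\g$ act by zero. Tensoring with
$K(\kappa)^{[1]}$ then preserves $\Cat$.

\subsection{Yangian}
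\label{ss:yangian}
The Yangian $\YN$ over $\kk$ (\cite{BT}) is generated by the coefficients of the
entries $t_{ij}(u)=\delta_{ij}+\sum_{r\ge1}t_{ij}^{(r)}u^{-r}$ of a matrix $t(u)$,
subject to
\begin{equation}
\label{eq:RTT}
(u-v-\sigma)\,t_1(u)t_2(v)=t_2(v)t_1(u)\,(u-v-\sigma).
\end{equation}
Here $\sigma$ is the flip of $\kk^n\otimes\kk^n$. Each
$f(u)\in1+u^{-1}\kk[[u^{-1}]]$ gives an automorphism $t(u)\mapsto f(u)t(u)$.

Let $U(\g,e)$ be the finite $W$-algebra of $e$. Let $\Sigma_e=e+\mathfrak v$, where
$\mathfrak v$ is a graded complement of $[\g,e]$ in $\g$. The following two facts
are needed only in subsection \ref{ss:all}.
\begin{enumerate}
\item[(W1)] $U(\g,e)$ is a truncated shifted Yangian. If all $n$ blocks of $e$ have
size $\ell$, it is the quotient of $\YN$ by the ideal generated by the
$t_{11}^{(r)}$ with $r>\ell$ (\cite{GT2}).
\item[(W2)] $U(\g,e)$ is a finite module over a central subalgebra whose maximal
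ideals are labelled by $\Sigma_e$. For $x\in\Sigma_e$, the algebra $U_x$ is the
matrix algebra of size $p^{\delta(e)}$ over the corresponding quotient of
$U(\g,e)$ (\cite{P2,GT1}).
\end{enumerate}

\subsection{Degenerate affine Hecke algebra}
The degenerate affine Hecke algebra of rank $d$ is generated by $\kk\Sym{d}$ and
commuting elements $\epsilon_1,\dots,\epsilon_d$. The relations are
$$\epsilon_{a+1}=s_a\epsilon_as_a+s_a,\qquad
s_a\epsilon_b=\epsilon_bs_a\quad(b\ne a,a+1).$$
Let $H$ be its quotient by the relation $\epsilon_1^\ell=0$; for $d=0$ put $H=\kk$.
Filter $H$ by $\deg\epsilon_a=1$, $\deg s_a=0$. The basis theorem
(\cite[Theorem 7.5.6]{K}) says that
\begin{equation}
\label{eq:grH}
\gr H=\kk[\epsilon_1,\dots,\epsilon_d]/(\epsilon_1^\ell,\dots,\epsilon_d^\ell)
\rtimes\Sym{d}.
\end{equation}
For a multipartition $\lambda$ of $d$, put $b_j=|\lambda^{(1)}|+\dots+|\lambda^{(j)}|$
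and
$$h_\lambda=\prod_{j=1}^{\ell-1}(\epsilon_1\cdots\epsilon_{b_j})
\sum_{w\in\Sym{\lambda}}w,\qquad M(\lambda)=Hh_\lambda .$$

\begin{Lem}
\label{lem:pres}
The module $M(\lambda)$ has dimension
$[\Sym{d}:\Sym{\lambda}]\prod_jj^{|\lambda^{(j)}|}$. It is presented by the generator
$v=h_\lambda$ and the relations
\begin{equation}
\label{eq:rel}
wv=v\quad(w\in\Sym{\lambda}),\qquad
\epsilon_1^jwv=0\quad(b_j\ge1,\ w\in\Sym{b_j}).
\end{equation}
\end{Lem}
\begin{proof}
The product $\epsilon_1\cdots\epsilon_b$ commutes with $\Sym{b}\times\Sym{d-b}$. This
gives the first relation. It also shows that $w\in\Sym{b_j}$ commutes with the
factors of $h_\lambda$ numbered $j,\dots,\ell-1$. Their product is divisible by
$\epsilon_1^{\ell-j}$, which gives the second relation.

Let $M'$ be the module presented by \eqref{eq:rel}. Write $j(a)=j$ when
$b_{j-1}<a\le b_j$. In $\gr M'$ the generator is fixed by $\Sym{\lambda}$ and killed by
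each $\epsilon_a^{j(a)}$. So $M'$ is spanned by the vectors
$w\epsilon_1^{r_1}\cdots\epsilon_d^{r_d}v$, where $r_a<j(a)$ and $w$ runs over
representatives of $\Sym{d}/\Sym{\lambda}$. The exponent of $\epsilon_a$ in $h_\lambda$ is
$\ell-j(a)$. Hence, by \eqref{eq:grH}, the images of these vectors in $H$ have
linearly independent leading terms.
\end{proof}

\subsection{Cyclotomic Schur algebra}
Let $\MM=\bigoplus_\lambda M(\lambda)$, the sum being over the multipartitions of $d$.
The \emph{degenerate cyclotomic Schur algebra} is $\Schur=\End_H(\MM)$.
Let $1_\lambda\in\Schur$ be the projection to $M(\lambda)$. Write $\nu\unlhd\lambda$ if
$$\sum_{j'<j}|\nu^{(j')}|+\sum_{i'\le i}\nu^{(j)}_{i'}\le
\sum_{j'<j}|\lambda^{(j')}|+\sum_{i'\le i}\lambda^{(j)}_{i'}\quad\text{for all }i,j.$$
The standard module $\Delta(\lambda)$ is the largest quotient of $\Schur1_\lambda$
killed by all $1_\nu$ with $\nu\not\unlhd\lambda$. We recall the following
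consequences of the semistandard basis theorem (\cite{DJM}; see
\cite{AMR,BK2,SW} for the degenerate case).
\begin{enumerate}
\item[(S1)] Let $X_1,\dots,X_\ell$ be infinite sets of variables. Then
$\dim1_\nu\Delta(\lambda)$ is the coefficient of
$X_1^{\nu^{(1)}}\cdots X_\ell^{\nu^{(\ell)}}$ in
$\prod_js_{\lambda^{(j)}}(X_j\cup\dots\cup X_\ell)$.
\item[(S2)] $\Delta(\lambda)$ has a unique simple quotient $L(\lambda)$, and
$\dim 1_\lambda L(\lambda)=1$. The $L(\lambda)$ form a complete set of non-isomorphic
simple modules. The numbers $d_{\lambda\mu}=[\Delta(\lambda):L(\mu)]$ vanish unless
$\mu\unlhd\lambda$, and $d_{\lambda\lambda}=1$.
\end{enumerate}
We put $d_{\lambda\mu}=0$ if $|\lambda|\ne|\mu|$, and define integers $c_{\mu\lambda}$ by
$$[L(\mu)]=\sum_\lambda c_{\mu\lambda}[\Delta(\lambda)].$$
The $d_{\lambda\mu}$ are the numbers expressed in \cite{EL} as values at $1$ of
parabolic $p$-Kazhdan-Lusztig polynomials of affine type $A$.

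\section{Drinfeld Functor}

\subsection{Tensor space}
Let $\TT=Z(\kk)\otimes V^{\otimes d}\in\Cat$, with the factors numbered $0,\dots,d$.
Write $v_\alpha$ for the basis vectors of $V$ and $E_{\alpha\beta}$ for the matrix
units, and put $\Omega=\sum E_{\beta\alpha}\otimes E_{\alpha\beta}$.
As in \cite{AS}, the degenerate affine Hecke algebra acts on $\TT$: the group
$\Sym{d}$ permutes the copies of $V$, and $\epsilon_a$ acts as
$\sum_{0\le b<a}\Omega_{ba}$. This action commutes with $\g$ and with $C$.

Let $v_\beta\in V_j$. If $\deg v_\alpha\ge j$, then $E_{\beta\alpha}\in\p$ and
$E_{\beta\alpha}z=\delta_{\alpha\beta}(\dim F_{j-1})z$. Therefore
\begin{equation}
\label{eq:Omega}
\begin{split}
\Omega(z\otimes v_\beta)
&=(\dim F_{j-1})\,z\otimes v_\beta+\sum_{\deg v_\alpha<j}E_{\beta\alpha}z\otimes v_\alpha\\
&=\sum_{\deg v_\alpha<j}E_{\beta\alpha}(z\otimes v_\alpha).
\end{split}
\end{equation}
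So $\Omega$ maps the submodule $Z(F_j)$ of $Z(\kk)\otimes V$ into $Z(F_{j-1})$. It follows
that $\TT$ is an $H$-module, and that every vector of $z\otimes\Gamma(\lambda)$
satisfies \eqref{eq:rel}.

Let $\overline{\TT}=\TT/\m_\chi\TT$. By the tensor identity, we may identify this
$H$-module with $V^{\otimes d}$ via $v\mapsto z\otimes v$. For $v_\beta\in V_j$ and
$v'\in V^{\otimes(d-1)}$, formula \eqref{eq:Omega} gives
$$\epsilon_1(v_\beta\otimes v')=ev_\beta\otimes v'
-\sum_{\deg v_\alpha<j}v_\alpha\otimes E_{\beta\alpha}v' .$$
Let $e^{(a)}$ denote $e$ acting on the $a$-th factor; it lowers the degree by one.
By the relations of $H$,
\begin{equation}
\label{eq:leading}
\epsilon_a=e^{(a)}+(\text{an operator preserving the degree})
\quad\text{on }\overline{\TT}.
\end{equation}

Let $\Lambda(n,d)$ be the set of $\nu\in\mathbb Z_{\ge0}^n$ with sum $d$. For such $\nu$,
let $\nu^+$ be the multipartition whose $j$-th component has the parts $\nu_i$ with
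$\pi_i=j$.

\begin{Pro}
\label{pro:tensor}
There is an isomorphism of modules over $U_e(\m)\otimes H$
$$\TT\cong U_e(\m)\otimes\bigoplus_{\nu\in\Lambda(n,d)}M(\nu^+),$$
in which $T$ acts on the $\nu$-th summand $1\otimes M(\nu^+)$ by $\xi t^\nu$.
\end{Pro}
\begin{proof}
Let $v^\nu$ be the tensor product of the vectors $v_{i,\pi_i}^{\otimes\nu_i}$, ordered
like the parts of $\nu^+$. Then $v^\nu\in\Gamma(\nu^+)$. By Lemma \ref{lem:pres}, the rule
$u\otimes hh_{\nu^+}\mapsto uh(z\otimes v^\nu)$ defines a homomorphism from the
right-hand side to $\TT$. Both sides have dimension $p^\delta N^d$, by the same
lemma and the multinomial theorem.

By Nakayama's lemma, it remains to see that the $v^\nu$ generate $\overline{\TT}$ over
$H$. Each basis tensor has the form $w\prod_a(e^{(a)})^{r_a}v^\nu$. By
\eqref{eq:leading}, it differs from $w\prod_a\epsilon_a^{r_a}v^\nu$ by terms of
higher degree. We conclude by descending induction on the degree.
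\end{proof}

\subsection{The functor}
Put $A=\End_H(\TT)$. For an $\Schur$-module $X$, define the $A$-module
$$D(X)=\Hom_H(\MM,\TT)\otimes_{\Schur}X .$$
Both $\g$ and $C$ act on $\TT$ through $A$, so $D(X)\in\Cat$. We call $D$ the
\emph{Drinfeld functor}, and use the same letter for all $d$.
We say that $e$ is \emph{$d$-stable} if $m_j\ge d$ for $j=1,\dots,\ell$.

\begin{Pro}
\label{pro:formal}
$(1)$ The functor $D$ is exact. The module $D(X)$ is free over $U_e(\m)$, and
\begin{equation}
\label{eq:chD}
\ch D(X)=\sum_{\nu\in\Lambda(n,d)}(\dim1_{\nu^+}X)\,t^\nu .
\end{equation}

$(2)$ The nonzero $D(L(\lambda))$ form a complete set of non-isomorphic simple
$A$-modules.

$(3)$ If $e$ is $d$-stable, $D$ is an equivalence from $\Schur$-modules to
$A$-modules.
\end{Pro}
\begin{proof}
By Proposition \ref{pro:tensor}, $\Hom_H(\MM,\TT)$ is the projective right
$\Schur$-module $U_e(\m)\otimes\bigoplus_\nu1_{\nu^+}\Schur$, and its endomorphism
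algebra is $A$. This gives (1), and (2) is the general property of Schur functors
(\cite[\S6.2]{G}). If $e$ is $d$-stable, every multipartition of $d$ is some
$\nu^+$. The projective module is then a generator, whence (3).
\end{proof}

When $e$ is $d$-stable, we regard multipartitions of size at most $d$ as dominant
weights of $R$. The order $\unlhd$ then extends to the order on $\mathbb Z^n$ by
partial sums. By \eqref{eq:chD}, $t^\lambda$ is the highest term of
$\ch D(L(\lambda))$ in this order.

\subsection{Adding Jordan blocks}
\label{ss:adding}
Let $e'\in\g'=\gl(V')$ be nilpotent with blocks of size at most $\ell$. Put
$V^+=V\oplus V'$ and $e^+=e\oplus e'$. Objects attached to $e'$ and $e^+$ are marked
by $'$ and ${}^+$. Given $d$, we can choose $e'$ so that $e^+$ is $d$-stable.

The one-parameter subgroup $t\mapsto1_V\oplus t1_{V'}$ lies in $C^+$. In this
subsection, and whenever we apply it, $Y_s$ denotes the weight space of weight $s$
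for this subgroup in a module $Y$.

\begin{Lem}
\label{lem:adding}
There are an integer $r$ and a nonzero $\g'$-module $Z'$, on which $\g$ acts by zero
and $C$ acts by a character, with the following property. Let $(Y^+,Y)$ be either
\begin{enumerate}
\item $(Z^+(E),Z(E_0))$, for a $P^+$-subquotient $E$ of a tensor power of $V^+$, or
\item $(D^+(X),D(X))$, for an $\Schur$-module $X$.
\end{enumerate}
Then $Y^+_s=0$ for $s<r$, and $Y_r^+\cong Y\otimes Z'$ as a module over $\g\oplus\g'$
and $C$.
\end{Lem}
\begin{proof}
(1) The weight $-1$ part of $\g^+$ is the abelian subalgebra
$\mathfrak a=\Hom(V',V)$. Each $y\in\mathfrak a$ satisfies $y^p=0$ in $U_{e^+}$. Put
$$\bar{\mathfrak a}=\mathfrak a/(\mathfrak a\cap\p^+)\cong
\bigoplus_{j'<j}\Hom(V'_{j'},V_j).$$
Since $E$ has no negative weights, $\mathfrak a\cap\p^+$ kills $\xi^+\otimes E_0$.
Hence the $\mathfrak a$-submodule of $Z^+(E)$ generated by $\xi^+\otimes E_0$ is
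$\bar S(\bar{\mathfrak a})\otimes\xi^+\otimes E_0$, where $\bar S$ is the symmetric
algebra modulo $p$-th powers of generators. The actions of $\p\oplus\p'$ and $C$ on
this space come from the natural action of $P\times P'$. Its component of top
degree is
$$E^\flat=(\det\bar{\mathfrak a})^{p-1}\otimes\xi^+\otimes E_0 .$$
Let $r$ be the weight of $(\det\bar{\mathfrak a})^{p-1}\otimes\xi^+$. By the
Poincar\'e-Birkhoff-Witt theorem, $Z^+(E)$ has no weight below $r$, and
$Z^+(E)_r=U_e(\m)\otimes U_{e'}(\m')\otimes E^\flat$. Thus $Z^+(E)_r$ is induced from
the $(\p\oplus\p')$-module $E^\flat$.

Put $\zeta=\prod_j\det(F_j/F_{j-1})^{\dim F'_{j-1}}$. On $P$ we have
$\det\bar{\mathfrak a}=\zeta$ and $\xi^+=\xi\zeta$. So
$E^\flat=\xi\zeta^p\otimes E_0$ as a $P$-module. The group $P'$ acts trivially on
$E_0$, so it acts on $E^\flat$ by a character independent of $E$. Let $Z'$ be the
$U_{e'}$-module induced from this character, with $C$ acting by $\zeta^p$.
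As $\zeta^p$ has zero differential, the claim follows.

(2) By (1), $\TT^+$ has no weight below $r$, and
$\TT^+_r=Z^+(\kk)_r\otimes V^{\otimes d}\cong\TT\otimes Z'$.
Consider a term $E_{\beta\alpha}\otimes E_{\alpha\beta}$ of $\Omega^+$ on
$Z^+(\kk)_r\otimes V$. If $v_\alpha\in V'$, its second factor acts by zero. If
$v_\alpha\in V$ and $v_\beta\in V'$, its first factor lies in $\mathfrak a$ and acts by
zero. So $\Omega^+$ acts as $\Omega$, and the isomorphism is $H$-linear.
Now apply $\Hom_H(\MM,-)\otimes_\Schur X$.
\end{proof}

Note that $Y\otimes Z'$ determines $Y\in\Cat$ up to isomorphism, by the
Krull-Schmidt theorem.

\section{Main results}

\subsection{}
We postpone the proof of the next proposition to Section \ref{sec:proof}.

\begin{Pro}
\label{pro:crucial}
The algebra $A=\End_H(\TT)$ is generated by the images of $\g$ and $C$.
\end{Pro}

Consequently, the submodules and homomorphisms of $A$-modules are the same as
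their subobjects and morphisms in $\Cat$.

\begin{Th}
\label{Th:standard}
For every multipartition $\lambda$, one has $D(\Delta(\lambda))\cong Z_\chi(\lambda)$.
\end{Th}
\begin{proof}
By Lemma \ref{lem:pres}, $D(\Schur1_\lambda)=\Hom_H(M(\lambda),\TT)$ is the space of
solutions of \eqref{eq:rel} in $\TT$. It contains $z\otimes\Gamma(\lambda)$, and hence
$Z(\Gamma(\lambda))$. On the other hand, \eqref{eq:leading} shows that the lowest
degree component of a solution in $\overline{\TT}$ lies in $\Gamma(\lambda)$. So the
solutions in $\overline{\TT}$ form a space of dimension at most $\dim\Gamma(\lambda)$.
As $\TT\cong\overline{\TT}{}^{\,\oplus p^\delta}$ over $H$, we get
$D(\Schur1_\lambda)=Z(\Gamma(\lambda))$. Thus $Z_\chi(\lambda)$ is a quotient of
$D(\Schur1_\lambda)$ in $\Cat$.

Suppose that $e$ is $d$-stable, where $d=|\lambda|$. By Propositions
\ref{pro:crucial} and \ref{pro:formal} (3), $Z_\chi(\lambda)\cong D(X)$ for a quotient
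$X$ of $\Schur1_\lambda$. Comparing \eqref{eq:chZ}, \eqref{eq:chD} and (S1), we find
$\dim1_\nu X=\dim1_\nu\Delta(\lambda)$ for all $\nu$. Hence $X$ is a quotient of
$\Delta(\lambda)$ of the same dimension, and $X\cong\Delta(\lambda)$.

In general, choose a $d$-stable $e^+$. Since $W^+(\lambda)_0=W(\lambda)$, the theorem for
$e$ follows from that for $e^+$ by Lemma \ref{lem:adding}.
\end{proof}

For a restricted multipartition $\mu$, put $L_\chi(\mu)=D(L(\mu))$.

\begin{Th}
\label{Th:simple}
$(1)$ For restricted $\mu$, the $\g$-module $L_\chi(\mu)$ is zero or simple.

$(2)$ For restricted $\mu$ and any multipartition $\kappa$,
$$D(L(\mu+p\kappa))\cong L_\chi(\mu)\otimes K(\kappa)^{[1]}.$$

$(3)$ Every simple $U_e$-module is isomorphic to $L_\chi(\mu)$ for exactly one
restricted $\mu$.
\end{Th}
\begin{proof}
(1) Suppose first that $e$ is $|\mu|$-stable. Then $Y=L_\chi(\mu)$ is a simple
object of $\Cat$, by Propositions \ref{pro:formal} and \ref{pro:crucial}. The
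connected group $C$ preserves each isotypic component of the $\g$-socle of $Y$.
Hence $Y=S\otimes K$ for a simple $\g$-module $S$ and a vector space $K$, with
$\End_\g(Y)=\End(K)$. We have to show that $\dim K=1$.

Conjugation gives a homomorphism $C\to\operatorname{Aut}(\End K)=PGL(K)$. Its image
preserves no proper nonzero subspace of $K$, because $Y$ is simple in $\Cat$.
The radical of a connected irreducible subgroup of $GL(K)$ consists of scalars.
So the radical of $C$, which contains the center of $R$, acts trivially on
$\End(K)$. The restriction of our homomorphism to the simply connected group
$R_1=\prod_jSL_{m_j}$ lifts to a linear action on $K$, and this action is
irreducible. Let $\omega$ be its highest weight.

A root vector of $R_1$ acts on $Y$ as an element of $\g$, so it commutes with
$\End(K)$. Its action on $K$ is therefore scalar and nilpotent, hence zero. Taking
commutators of opposite root vectors, we see that $p$ divides
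$\langle\omega,\alpha^\vee\rangle$ for each simple root $\alpha$ of $R_1$.

The action of $R_1$ on $Y$ is the tensor product of its action on $K$ with an action
on $S$. The center of $R$ commutes with $\End(K)$, so it acts through the factor
$S$. Consider the $R$-module
$$\xi^{-1}\otimes Y/\m_\chi Y=\xi^{-1}\otimes(S/\m_\chi S)\otimes K,$$
and take the eigenspace of the center of $R$ which contains the weight $\mu$.
It has highest weight $\mu$, and as an $R_1$-module it has the form $S_1\otimes K$.
So $\mu$ restricts to $\eta+\omega$ on $R_1$, where $\eta$ is a maximal, hence
dominant, weight of $S_1$. It follows that
$\langle\omega,\alpha^\vee\rangle\le\langle\mu,\alpha^\vee\rangle<p$. Thus $\omega=0$ and
$\dim K=1$.

For general $e$, choose a $|\mu|$-stable $e^+$, and put $Y^+=D^+(L(\mu))$. Any nonzero
$v\in Y^+_r$ generates $Y^+$ over $\g^+$ and is killed by $\mathfrak a$. So it
generates $Y^+_r$ over $\g\oplus\g'$. By Lemma \ref{lem:adding},
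$L_\chi(\mu)\otimes Z'$ is zero or simple over $\g\oplus\g'$, which proves (1).

(2) Put $\lambda=\mu+p\kappa$ and $d=|\lambda|$, and suppose first that $e$ is
$d$-stable. By (1), $Y=L_\chi(\mu)\otimes K(\kappa)^{[1]}$ is simple in $\Cat$. The
natural modules of the factors of $R$ are $C$-subquotients of $V$, so $K(\kappa)$ is a
$C$-subquotient of $V^{\otimes|\kappa|}$. Moreover $V^{[1]}\subset S^pV$ is a
$GL(V)$-subquotient of $V^{\otimes p}$ on which $\g$ acts by zero. Finally,
$L_\chi(\mu)$ is a subquotient of $Z(\kk)\otimes V^{\otimes|\mu|}$, since every simple
module of a finite-dimensional algebra occurs in a faithful one.
Hence $Y$ is a subquotient of $Z(\kk)\otimes V^{\otimes d}$. By Propositions
\ref{pro:crucial} and \ref{pro:formal} (2), $Y\cong D(L(\nu))$ for some $\nu$. The highest
term of $\ch Y$ is $t^{\lambda}$, so $\nu=\lambda$.

For general $e$, apply this to a $d$-stable $e^+$ and take the weight space of weight
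$r$. The module $K^+(\kappa)$ has no negative weights, and $K^+(\kappa)_0=K(\kappa)$
(\cite[\S6.5]{G}). So Lemma \ref{lem:adding} gives (2).

(3) A simple $U_e$-module $S$ contains a simple $u(\p)$-module. The nilradical of
$\p$ acts on the latter by zero. By Curtis' theorem, it is a quotient of
$\xi\otimes W(\lambda)$ for some restricted $\lambda$. Hence $S$ is a quotient of
$Z_\chi(\lambda)\cong D(\Delta(\lambda))$. By exactness, $S$ is a $\g$-composition factor
of some $D(L(\mu+p\kappa))$. By (1) and (2), $S\cong L_\chi(\mu)$.

Suppose that also $S\cong L_\chi(\mu')$. Then $\Hom_\g(L_\chi(\mu),L_\chi(\mu'))$ is a
one-dimensional $C$-module with zero differential. Such a character is the $p$-th
power of a Laurent monomial in the determinants of the factors of $R$. So there
are one-dimensional modules $K(\kappa)$, $K(\kappa')$ with
$$L_\chi(\mu)\otimes K(\kappa)^{[1]}\cong L_\chi(\mu')\otimes K(\kappa')^{[1]}
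\quad\text{in }\Cat.$$
By (2), $D(L(\mu+p\kappa))\cong D(L(\mu'+p\kappa'))\ne0$. The two multipartitions have
the same size by \eqref{eq:chD}. They are then equal by Propositions
\ref{pro:crucial} and \ref{pro:formal} (2). Hence $\mu=\mu'$.
\end{proof}

\subsection{Multiplicity Formula}
For a restricted $\mu$, put
\begin{equation}
\label{eq:De}
\mathsf d_e(\mu)=\sum_{\lambda\unlhd\mu}c_{\mu\lambda}
\prod_{j=1}^{\ell}s_{\lambda^{(j)}}(1^{q_j}).
\end{equation}
Let $\mathcal X_e$ be the set of restricted $\mu$ with $\mathsf d_e(\mu)\ne0$.

\begin{Th}
\label{Th:main}
Let $p$ be any prime and $e\in\gl_N$ any nilpotent element.

$(1)$ The modules $L_\chi(\mu)$, $\mu\in\mathcal X_e$, form a complete set of
non-isomorphic simple $U_e$-modules. If $\mu\in\mathcal X_e$, then each $\mu^{(j)}$ has at
most $q_j$ parts.

$(2)$ For $\mu\in\mathcal X_e$, the multiplicity of $L_\chi(\mu)$ in the $\g$-module
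$Z_\chi(\lambda)$ is
$$[Z_\chi(\lambda):L_\chi(\mu)]=\sum_\kappa d_{\lambda,\mu+p\kappa}\dim K(\kappa).$$

$(3)$ For restricted $\mu$, one has
$[L_\chi(\mu)]=\sum_\lambda c_{\mu\lambda}[Z_\chi(\lambda)]$ in the Grothendieck group of
$\Cat$. Moreover,
$$\ch L_\chi(\mu)=\sum_\lambda c_{\mu\lambda}\prod_js_{\lambda^{(j)}}(t_i\mid\pi_i\ge j),
\qquad \dim L_\chi(\mu)=p^{\delta}\,\mathsf d_e(\mu).$$
\end{Th}
\begin{proof}
Apply the exact functor $D$ to the identities
$$[\Delta(\lambda)]=\sum_\nu d_{\lambda\nu}[L(\nu)],\qquad
[L(\mu)]=\sum_\lambda c_{\mu\lambda}[\Delta(\lambda)].$$
Theorems \ref{Th:standard} and \ref{Th:simple}, with \eqref{eq:chZ} and
Proposition \ref{pro:formal} (1), give (2) and (3). By (3), $L_\chi(\mu)\ne0$ exactly
when $\mu\in\mathcal X_e$. In that case $Z_\chi(\mu)\ne0$, since it maps onto
$L_\chi(\mu)$. Now (1) follows from Theorem \ref{Th:simple}.
\end{proof}

\begin{Rem}
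The label of a simple module can be described without the Schur algebra. Order the
multipartitions first by size and then by $\unlhd$. By (2), $\mu$ is the least
$\lambda$ such that $L_\chi(\mu)$ occurs in $Z_\chi(\lambda)$.
\end{Rem}

\begin{Rem}
All of the numbers $d_{\lambda\nu}$ are seen by the Lie algebra. Indeed, if $e$ is
$|\lambda|$-stable, then $D$ kills no simple module, and $d_{\lambda\nu}$ is the
multiplicity of $D(L(\nu))$ in $Z_\chi(\lambda)$ in the category $\Cat$.
\end{Rem}

\begin{Ex}
For $e=0$, the algebra $\Schur$ is Morita equivalent to the classical Schur algebra
$S(d,d)$, and Theorem \ref{Th:simple} reduces to the theorems of Curtis and
Steinberg for $GL_N$.

For arbitrary $e$ and $d=1$, let $\square_j$ be the multipartition with one box in
the $j$-th component. Then $M(\square_j)\cong\kk[\epsilon_1]/(\epsilon_1^j)$, and
$[L(\square_j)]=[\Delta(\square_j)]-[\Delta(\square_{j+1})]$, the last term being absent
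for $j=\ell$. Hence $\dim L_\chi(\square_j)=p^\delta m_j$.
\end{Ex}

\subsection{Arbitrary $p$-characters and the Yangian}
\label{ss:all}
In characteristic $p$, a simple $\YN$-module need not have a highest weight vector.
So we check directly that it comes from a $W$-algebra.

\begin{Lem}
\label{lem:trunc}
Let $M$ be a finite-dimensional simple $\YN$-module. Then $f(u)t(u)$ acts on $M$ as
a polynomial in $u^{-1}$, for some $f(u)\in1+u^{-1}\kk[[u^{-1}]]$.
\end{Lem}
\begin{proof}
For $X\in\End(\kk^n\otimes M)\otimes\kk((u^{-1}))$, consider the equation
$$(u-v)[X_1,t_2(v)]=\sigma X_1t_2(v)-t_2(v)X_1\sigma .$$
Its coefficients in $v$ form a linear system over $\kk[u]$, and $t(u)$ is a solution
by \eqref{eq:RTT}. Let $X=Bu^s+(\text{lower powers of }u)$ be a solution with
$B\ne0$. The coefficient of $u^{s+1}$ gives $[B_1,t_2(v)]=0$. By Schur's lemma,
$B\in\End(\kk^n)\otimes1$. The coefficient of $v^0$ gives
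$[X_1,t_2^{(1)}]=[X_1,\sigma]$. Hence $[B_1,\sigma]=0$, and $B$ is a scalar.

So a fixed diagonal entry is nonzero in every nonzero solution, and the solution
space is one-dimensional over $\kk((u^{-1}))$. It is therefore spanned by a solution
with entries in $\kk[u]$. After rescaling, this solution is a polynomial in $u^{-1}$
with constant term $1$. It equals $f(u)t(u)$ for some $f(u)$ of the required form.
\end{proof}

For $x\in\gl_N$, with $e_c$ as in subsection \ref{ss:reduced}, put
$\mathcal X_x=\prod_c\mathcal X_{e_c}$. For $\mu=(\mu_c)\in\mathcal X_x$, put
$\mathsf d_x(\mu)=\prod_c\mathsf d_{e_c}(\mu_c)$.

\begin{Th}
\label{Th:all}
Let $p$ be any prime.

$(1)$ The simple $\gl_N$-modules are labelled by the pairs $(x,\mu)$ with $x\in\gl_N$
and $\mu\in\mathcal X_x$. Their dimensions are $p^{\delta(x)}\mathsf d_x(\mu)$.

$(2)$ The simple modules of the truncated shifted Yangian $U(\g,e)$ are labelled by
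the pairs $(x,\mu)$ with $x\in\Sigma_e$ and $\mu\in\mathcal X_x$. Their dimensions are
$p^{\delta(x)-\delta(e)}\mathsf d_x(\mu)$.

$(3)$ Up to the automorphisms $t(u)\mapsto f(u)t(u)$, the finite-dimensional simple
$\YN$-modules are the modules in $(2)$ for $e$ of Jordan type $(\ell^n)$, $\ell\ge1$.
\end{Th}
\begin{proof}
(1) follows from Theorem \ref{Th:main} and \eqref{eq:KW}, and (2) follows from (1) and
(W2). Lemma \ref{lem:trunc} and (W1) give (3).
\end{proof}

\section{Proof of Proposition \ref{pro:crucial}}
\label{sec:proof}
We place $\TT$ in a one-parameter family, compute its limit, and compare dimensions.

\subsection{}
For $\tau\in\kk^\times$, the nilpotent element $\tau^{-2}e$ has the same $P$, $\m$, $\xi$
and $C$ as $e$. Let $Z_\tau$ and $\TT_\tau=Z_\tau\otimes V^{\otimes d}$ be the modules
$Z(\kk)$ and $\TT$ attached to it. Let
$B_\tau\subset\End_H(\TT_\tau)$ be the subalgebra generated by $\g$ and $C$.

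The element of $P$ which acts on $V_j$ by $\tau^{2j}$ conjugates $e$ into $\tau^{-2}e$ and
normalizes $C$. It induces an $H$-linear isomorphism $\TT_1\to\TT_\tau$ carrying
$B_1$ to $B_\tau$. So it is enough to prove $B_\tau=\End_H(\TT_\tau)$ for a single $\tau$.

For $y\in\g$, put $\hat y=\tau y-\tau^{-1}\chi(y)$. Let $y_1,\dots,y_\delta$ be the
matrix units in $\m$. Since $y_i^{[p]}=0$ and $\chi(\p)=0$, the following relations
hold on $Z_\tau$:
\begin{equation}
\label{eq:family}
\begin{aligned}
&[\hat y,\hat y']=\tau\,\widehat{[y,y']}+\chi([y,y']),
&&\hat y_i^{\,p}=0,\\
&\hat yz=\tau\,d\xi(y)z\quad(y\in\p),
&&g\hat yg^{-1}=\widehat{\Ad_gy},\quad gz=\xi(g)z\quad(g\in C).
\end{aligned}
\end{equation}
The vectors $\hat y_1^{r_1}\cdots\hat y_\delta^{r_\delta}z$ with $0\le r_i<p$ form a basis
of $Z_\tau$. We use it to identify each $Z_\tau$ with the vector space
$$O=\kk[y_1,\dots,y_\delta]/(y_1^p,\dots,y_\delta^p).$$
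The relations \eqref{eq:family} suffice to rewrite any word applied to $z$ in this
basis. Hence the matrices of $\hat y$ and of $g\in C$ on $O$ are polynomials in $\tau$.
We may evaluate them at $\tau=0$, where \eqref{eq:family} still holds. The value
$\bar g$ of the matrix of $g$ is invertible, with inverse $\overline{g^{-1}}$.

\subsection{}
Let $\tau=0$. Since $\chi([\m,\m])=0$, the operator $\hat y_i$ is multiplication by $y_i$
on $O$. For $y\in\p$, the operator $\hat y$ is the derivation
$$\sum_i\chi([y,y_i])\frac{\partial}{\partial y_i}
=\sum_i\tr([e,y]y_i)\frac{\partial}{\partial y_i}.$$
The space $[e,\p]$ lies in the nilradical of $\p$ and has dimension
$\dim\p-\dim\cc=\delta$. So it is the whole nilradical, which the trace form identifies
with $\m^*$. Thus every $\partial/\partial y_i$ occurs among the $\hat y$. The operators
$y_i$ and $\partial/\partial y_i$ act irreducibly on $O$, so they generate $\End(O)$.

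On $\TT_\tau=O\otimes V^{\otimes d}$, the element $\hat y$ acts as
$\hat y\otimes1+\tau(1\otimes y)$, and $g\in C$ acts as $g\otimes g^{\otimes d}$. At $\tau=0$
these operators become $\hat y\otimes1$ and $\bar g\otimes g^{\otimes d}$. Let $B_0$ be the
algebra they generate. It contains $\End(O)\otimes1$, and hence each
$1\otimes g^{\otimes d}$.

The elements $g^{\otimes d}$ span $(\cc^{\otimes d})^{\Sym{d}}$. Indeed, a linear form on
this space is the same as a homogeneous polynomial of degree $d$ on $\cc$, and $C$ is
dense in $\cc$. Therefore
\begin{equation}
\label{eq:B0}
B_0=\End(O)\otimes(\cc^{\otimes d})^{\Sym{d}}.
\end{equation}
Choose words in the $\hat y$ and the $g$ whose values at $\tau=0$ form a basis of $B_0$.
They remain linearly independent for all but finitely many $\tau$. For these $\tau$,
\begin{equation}
\label{eq:lower}
\dim B_\tau\ge\dim B_0 .
\end{equation}
If $d=0$, this finishes the proof.

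\subsection{}
Let $d\ge1$. For $\tau\ne0$, the algebra $\End_H(\TT_\tau)$ is the commutant of $\Sym{d}$
and of the operator
$$\tau^2\epsilon_1=\sum_{\alpha,\beta}
\bigl(\tau\hat E_{\beta\alpha}+\chi(E_{\beta\alpha})\bigr)\otimes E_{\alpha\beta}^{(1)} .$$
This operator is a polynomial in $\tau$, and its value at $\tau=0$ is $1\otimes e^{(1)}$.
An operator commuting with $\Sym{d}$ and $1\otimes e^{(1)}$ commutes with every
$1\otimes e^{(a)}$. So the commutant at $\tau=0$ is the right-hand side of
\eqref{eq:B0}. The commutant is the kernel of a linear map depending polynomially
on $\tau$. Hence
$$\dim\End_H(\TT_\tau)\le\dim B_0$$
for all but finitely many $\tau$. Together with \eqref{eq:lower} and the inclusion
$B_\tau\subset\End_H(\TT_\tau)$, this gives $B_\tau=\End_H(\TT_\tau)$ for some $\tau\ne0$.
Proposition \ref{pro:crucial} is proved. \qed

\end{document}
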